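\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Dimensions of Non-conformal Hyperbolic Sets]{Dimensions of Smooth Non-conformal Hyperbolic Sets in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper studies hyperbolic basic sets in dimension three without any conformality assumption. Suppose that the diffeomorphism is $C^\infty$, and that the two-dimensional invariant bundle has a dominated splitting or a periodic eigenvalue with non-real square. We prove that the Hausdorff and box dimensions of the stable and unstable slices do not depend on the point, and that they add up to those of the basic set. The hypothesis is $C^1$ open and dense, and involves no transversality, thinness or bunching. Under an explicit non-integrability condition, both dimensions are given by pressure equations and are continuous with respect to the dynamics. The smoothness cannot be lowered: for every finite $r$ there is a dominated $C^r$ horseshoe for which the sum formula fails at every point.
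\end{abstract}

\maketitle

\section{Introduction}

The dimension of a hyperbolic set is usually computed in two steps. One first finds the dimensions of its slices by stable and unstable manifolds, and then shows that they add up. For surface horseshoes this was done by McCluskey and Manning \cite{mm}, Takens \cite{tak}, and Palis and Viana \cite{pv}. For conformal hyperbolic sets in higher dimension, see \cite{pes}. J.~Wang, J.~Wang, Cao and Zhao \cite{wwcz} treated average conformal basic sets of $C^1$ diffeomorphisms, on which every ergodic measure has one positive and one negative Lyapunov exponent; see also \cite{wri}. They proved the sum formula, the equality of Hausdorff and box dimension, and the continuity of the dimension.

These proofs use holonomies that are Lipschitz, or H\"older with exponent arbitrarily close to one. Without conformality the holonomies can be much worse, and it is not even clear that different stable slices have the same dimension. Hasselblatt and Schmeling \cite{hs} conjectured that the sum formula nevertheless holds, at least generically or under mild hypotheses. Its analogue for hyperbolic measures is a theorem of Barreira, Pesin and Schmeling \cite{bps}.

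In this paper we remove average conformality in dimension three, the first dimension in which it is a restriction. We prove the sum formula for an explicit open and dense class of $C^\infty$ basic sets, which contains all those with a dominated splitting into lines. We also show that this statement is false in every finite smoothness.

\subsection{Notions and Set-up}
Let $f$ be a diffeomorphism of a closed three-dimensional Riemannian manifold $M$. A \emph{basic set} $\Lambda$ is a transitive, locally maximal hyperbolic set. We assume that $\Lambda$ is infinite and, replacing $f$ by $f^{-1}$ if necessary, that $\dim E^u=1$ and $\dim E^s=2$. For $p\in\Lambda$ and small $\beta>0$, the sets $W^s_\beta(p)\cap\Lambda$ and $W^u_\beta(p)\cap\Lambda$ are the \emph{stable} and \emph{unstable slices}. The continuation of $\Lambda$ for a nearby diffeomorphism $g$ is denoted by $\Lambda_g$. We consider three conditions.
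\begin{enumerate}
\item[(D)] There is a dominated splitting $E^s=E^c\oplus E^{ss}$ over $\Lambda$, where $E^{ss}$ is the more strongly contracted line.
\item[(N)] Condition (D) holds, and for some $p\in\Lambda$ no $C^\infty$ plane field along a neighbourhood of $p$ in $W^u(p)$ agrees with $E^u\oplus E^{ss}$ at the points of $\Lambda$.
\item[(R)] Some periodic point of $\Lambda$ has a stable eigenvalue whose square is not real.
\end{enumerate}
For a linear map $A$ with singular values $\alpha_1\ge\alpha_2$, put $\varphi^s(A)=\alpha_1^s$ if $0\le s\le1$, and $\varphi^s(A)=\alpha_1\alpha_2^{s-1}$ if $s\ge1$. With $P_\Lambda$ denoting the additive or sub-additive topological pressure, define $t_u$ and $t_s$ by
\[
P_\Lambda\big(f,-t_u\log\|Df|_{E^u}\|\big)=0,\qquad
P_\Lambda\big(f,\{\log\varphi^{t_s}(Df^n|_{E^s})\}\big)=0 .
\]

\subsection{Dimension of Non-conformal Hyperbolic Sets}
The sum formula is known for certain thin solenoids satisfying transversality conditions, by Hasselblatt and Schmeling \cite{hs}, Mohammadpour, Przytycki and Rams \cite{mpr}, and Bortolotti and da Silva \cite{bs}. D\'iaz, Gelfert, Gr\"oger and J\"ager \cite{dggj} proved it for the box dimension of certain invariant graphs.

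Hochman's inverse theorem for entropy \cite{hoc} has made it possible to dispense with transversality in related problems. It was applied to planar self-affine sets by B\'ar\'any, Hochman and Rapaport \cite{bhr}, and to Weierstrass-type graphs by Ren and Shen \cite{rs}. Recently Li, Pan, Tong and Xu \cite{lptx} proved that the dimension of a surface repeller is the zero of the singular value pressure, provided that the repeller is generic, or dominated and non-integrable. Part (3) of Theorem \ref{A} below is a counterpart of their result for diffeomorphisms. Parts (1) and (2) also cover the integrable case, in which the pressure formula can fail.

\subsection{Statement of Main Results}

\begin{maintheorem}\label{A}
Let $\Lambda$ be a basic set of a $C^\infty$ diffeomorphism $f$ of a three-dimensional manifold, satisfying \textup{(D)} or \textup{(R)}. Then the box dimensions of $\Lambda$ and of all its slices exist. Let $\dim$ stand for $\dim_H$ or for $\dim_B$.
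\begin{enumerate}
\item[(1)] The dimensions of the slices do not depend on $p\in\Lambda$ or on $\beta$, and
\begin{equation}\label{sum}
\dim\Lambda=\dim\big(W^u_\beta(p)\cap\Lambda\big)+\dim\big(W^s_\beta(p)\cap\Lambda\big).
\end{equation}
\item[(2)] If $C^\infty$ diffeomorphisms $g$ tend to $f$ in the $C^1$ topology, then
\[\liminf\dim\Lambda_g\ge\dim\Lambda.\]
\item[(3)] If \textup{(N)} or \textup{(R)} holds, then $\dim_H\Lambda=\dim_B\Lambda=t_u+t_s$, and in \textup{(2)} we have $\dim\Lambda_g\to\dim\Lambda$.
\end{enumerate}
\end{maintheorem}

Conditions (D) and (R) are $C^1$ open. If (D) fails, then by \cite[Proposition 2.1]{bdp} and Franks' lemma a $C^1$-small perturbation creates a periodic point whose stable return derivative is a homothety. A further perturbation gives (R). So, near any three-dimensional basic set, \eqref{sum} holds for a $C^1$ open and dense set of $C^\infty$ diffeomorphisms.

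Part (3) is false under (D) alone. The stable slices can be Bedford--McMullen carpets \cite{mcm}, and the dimension can be discontinuous \cite{bdv}. The next theorem shows that the smoothness assumption is needed too.

\begin{maintheorem}\label{B}
For every integer $r\ge1$ there is a $C^r$ diffeomorphism of $M$ with a basic set $\Lambda$ satisfying \textup{(D)} and having the following property. For each of $\dim_H$, $\underline{\dim}_B$ and $\overline{\dim}_B$, the dimension of the stable slice depends on the point, and \eqref{sum} fails at every $p\in\Lambda$ for all sufficiently small $\beta$.
\end{maintheorem}

We do not settle the case of $C^\infty$ basic sets satisfying neither (D) nor (R), and we do not treat higher dimensions.

Several tools are adapted from earlier work. The charts of Lemma \ref{charts} are a uniform version of the higher order templates of Eskin, Potrie and Zhang \cite{epz}, which extend those of Tsujii and Zhang \cite{tz}. Lemma \ref{lower} is a form of the Ledrappier--Young formula \cite{ly}, and Theorem \ref{growth} follows the entropy growth scheme of \cite{hoc,bhr,rs}. The comparison of scales in the proof of Theorem \ref{A} is modelled on the theory of carpets \cite{mcm,lg}. The main new ingredient is Theorem \ref{nonflat}, which transfers separation from one stable slice to most others.

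Section \ref{prel} collects the preliminaries, and Section \ref{proofs} contains the proofs of both theorems.

\section{Definitions and Preliminaries}\label{prel}

Logarithms are to base $2$. We write $A\lesssim B$ for $A=O(B)$, and $A\asymp B$ if $A\lesssim B\lesssim A$. Except in the proof of Theorem \ref{B}, $f$ is $C^\infty$. Passing to the return map of one piece of the spectral decomposition affects neither the hypotheses nor the conclusions of Theorem \ref{A}. We therefore assume that $f|_\Lambda$ is mixing.

\subsection{Entropy and Horseshoes}
Let $H_i(\theta)$ be the Shannon entropy of a probability measure $\theta$ on $\mathbb R$ with respect to the dyadic intervals of length $2^{-i}$. For a real random variable $X$, let $X_i$ be the interval of this partition containing $X$. The entropy $H_i$ changes by $O(1)$ under translations, scalings by factors $\asymp1$, and displacements of size $O(2^{-i})$. The function $H_{i+k}-H_i$ is concave, and $H_i(\mu*\theta)\ge H_i(\mu)-O(1)$. We use Hochman's inverse theorem in the following averaged form.

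\begin{theorem}[{\cite[Theorem 2.7]{hoc}}]\label{inverse}
Given $\eps,C>0$ and $k\in\mathbb N$, there is $\delta>0$ such that the following holds for all large $R$. Let $\mu,\theta$ be probability measures on intervals of length $C$ with $H_R(\mu*\theta)<H_R(\mu)+\delta R$. Then all but $\eps R$ of the integers $1\le i\le R$ satisfy
\[
H_{i+k}(\mu)-H_i(\mu)>(1-\eps)k\quad\text{or}\quad H_{i+k}(\theta)-H_i(\theta)<\eps k .
\]
\end{theorem}

The next statement combines the sub-additive variational principle \cite{cfh} with Katok's horseshoe theorem, in the form of \cite[Theorem 3.3]{acw}. A \emph{horseshoe} is a totally disconnected basic set.

\begin{theorem}\label{katok}
Let $0<s<t_s$. Then some ergodic measure on $\Lambda$ has stable exponents $-\chi_1\ge-\chi_2$ and entropy $h>\max\{s\chi_1,\chi_1+(s-1)\chi_2\}$. For every $\eps>0$ there is a horseshoe $\Lambda'\subset\Lambda$ with entropy greater than $h-\eps$, whose stable exponents are uniformly $\eps$-close to $-\chi_1,-\chi_2$. It satisfies \textup{(D)} if $\chi_1<\chi_2$.
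\end{theorem}

\subsection{Coding and Slices}
Fix a Markov partition of small diameter, with mixing subshift $(\Sigma,\sigma)$ and coding $\pi:\Sigma\to\Lambda$; see \cite{bow}. We write $\xi\in\Sigma$ as $(\omega,x)$, with \emph{past} $\omega=\xi_{-1}\xi_{-2}\cdots$ and \emph{future} $x=\xi_0\xi_1\cdots$. All words and concatenations are understood to be admissible. If $w$ is a prefix of a past, then $[w]$ is its cylinder, and the future $x^w$ is defined by $\sigma^{|w|}(\omega,x^w)=(w\omega,x)$. For a symbol $e$, let $\Sigma_e^+$ be the set of futures starting with $e$, and $\Sigma_e^-$ the set of pasts compatible with them.

For $x\in\Sigma_e^+$, put $K_x=\pi(\Sigma_e^-\times\{x\})$. Every stable slice is covered by finitely many sets $K_x$. It also contains a forward iterate of some $K_x$, with any prescribed first symbol of $x$.

\begin{lemma}\label{diamond}
There is $\eps_0>0$ with the following property. If two sequences agree at times $i<j$, and the orbits they code are $\eps_0$-close between these times, then the sequences agree between these times.
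\end{lemma}
\begin{proof}
Complete the two words by a common past and a common future, each containing all words. By expansivity the resulting sequences code the same point. This point has dense forward and backward orbits. Hence its orbit avoids the boundaries of the rectangles, and it has only one code.
\end{proof}

Let $\cN(A,\delta)$ be the least number of sets of diameter at most $\delta$ that cover $A$. Since $\dim E^u=1$, the stable holonomies are uniformly bi-Lipschitz, and the unstable slices have positive $t_u$-dimensional Hausdorff measure and covering numbers $\asymp\delta^{-t_u}$; see \cite{pes}. Taking a net in one unstable fibre of each rectangle, we obtain:
\begin{enumerate}
\item[(U)] There is a set of $O(\delta^{-t_u})$ futures such that every future $x$ has a companion $x'$ in this set, with the same first symbol, for which $d(\pi(\omega,x),\pi(\omega,x'))\le\delta$ for all $\omega$. There are also $\gtrsim\delta^{-t_u}$ sets $K_x$ at mutual distance greater than $\delta$.
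\end{enumerate}
Therefore
\begin{equation}\label{boxsum}
\delta^{-t_u}\inf_x\cN(K_x,\delta)\lesssim\cN(\Lambda,\delta)\lesssim\delta^{-t_u}\sup_x\cN(K_x,\delta).
\end{equation}
The slicing inequality for Lipschitz maps \cite[2.10.25]{fed}, applied to the projection along stable leaves, gives
\begin{equation}\label{slicing}
\dim_H\Lambda\ge t_u+\inf_x\dim_HK_x .
\end{equation}

The following bound is analogous to that of \cite{fs} for repellers.

\begin{lemma}\label{upper}
If $s>t_s$, then $\sup_x\cN(K_x,\delta)\lesssim\delta^{-s}$. Hence $\overline{\dim}_B\Lambda\le t_u+t_s$. Moreover, $t_s$ is upper semicontinuous in the $C^1$ topology.
\end{lemma}
\begin{proof}
The pressure equals $\lim\frac1n\log Z_n=\inf\frac1n\log Z_n$, where $Z_n$ is the sum over $n$-cylinders of $\sup\varphi^s(Df^n|_{E^s})$. This gives the last assertion, and shows that $Z_n\to0$ exponentially.

Put $\cN(\delta)=\sup_x\cN(K_x,\delta)$. We have $K_x=\bigcup_{|w|=n}f^n(K_{x^w})$. Consider the first singular value of $Df^n|_{E^s}$ if $s\le1$, and the second if $s>1$. Divide $K_{x^w}$ into $O(n)$ parts according to the dyadic size $\alpha$ of this singular value. Cover each part by $\cN(\delta/\alpha)$ sets of diameter $\delta/\alpha$. If $\delta$ is small in terms of $n$, linear approximation shows that the image of each of these sets is covered by $O(\alpha^{-s}\sup\varphi^s)$ sets of diameter $\delta$. Thus, for large $n$,
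\[
\delta^s\cN(\delta)\le CnZ_n\max_\alpha\,(\delta/\alpha)^s\cN(\delta/\alpha),
\]
where $\alpha$ takes finitely many values in $(0,\frac12]$. Choosing $n$ with $CnZ_n\le1$, we see that $\delta^s\cN(\delta)$ stays bounded as $\delta\to0$.
\end{proof}

\subsection{Projection along Strong Stable Leaves}
Assume (D), and use an adapted metric. For a word $w$ of length $n$, let
\[a(w)=-\log\|Df^n|_{E^c}\|,\qquad b(w)=-\log\|Df^n|_{E^{ss}}\|,\]
evaluated at some point $\pi(\omega,x^w)$. Up to bounded errors, these numbers are additive and independent of the chosen point. The numbers $a(w)$, $b(w)$ and $b(w)-a(w)$ are all $\asymp n$.

The strong stable leaves form a smooth foliation of each stable leaf \cite{hps}, and $f$ acts on the one-dimensional leaf spaces by smooth contractions. By non-stationary linearization \cite{kl}, the leaf spaces carry invariant affine structures. Choose the affine coordinate with value $0$ and unit derivative along $E^c$ at a base point of $K_x$, whose past depends only on the first symbol of $x$. Orientations can be chosen continuously, because $\Sigma$ is totally disconnected. Let $F_x(\omega)$ be the coordinate of $\pi(\omega,x)$. It is continuous in $(\omega,x)$, and
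\begin{equation}\label{affine}
F_x(w\omega)=r_{w,x}F_{x^w}(\omega)+c_{w,x},\qquad |r_{w,x}|\asymp2^{-a(w)}.
\end{equation}
By bounded distortion, $r_{w,x}/r_{w,x'}\to1$ as $d(x,x')\to0$, uniformly in $w$.

The number $|F_x(\omega)-F_x(\omega')|$ is comparable to the distance from $\pi(\omega',x)$ to the local strong stable leaf of $\pi(\omega,x)$. For $\omega,\omega'\in[w]$ we have
\begin{equation}\label{dist}
|F_x(\omega)-F_x(\omega')|\lesssim d(\pi(\omega,x),\pi(\omega',x))\lesssim|F_x(\omega)-F_x(\omega')|+2^{-b(w)}.
\end{equation}
To see this, join the preimages under $f^{|w|}$ by a strong stable arc and an arc in the cone around $E^c$, and iterate forward. Finally, Lemma \ref{diamond} shows that distinct words $w,w'$ with the same length and the same last symbol satisfy
\begin{equation}\label{sep}
d(\pi(w\omega,x),\pi(w'\omega',x))\gtrsim2^{-b(w)}.
\end{equation}

\section{Proof of Main Results}\label{proofs}

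We assume (D) until the last step of the proof of Theorem \ref{A}. Fix a symbol $e$, and define a pseudometric on $\Sigma_e^-$ by
\[
\rho(\omega,\omega')=\max_{x\in\Sigma_e^+}|F_x(\omega)-F_x(\omega')|.
\]

\begin{definition}
A set of pairs of pasts in $\Sigma_e^-$ is \emph{$L$-separated} if there are constants $C,n_0$ with the following property. For each pair $(\omega,\omega')$ in the set, every future word $v$ starting with $e$ and of length $|v|\ge n_0$ has an extension by $L$ symbols on whose cylinder
\[|F_x(\omega)-F_x(\omega')|\ge2^{-C|v|}.\]
\end{definition}

\begin{theorem}\label{nonflat}
\textup{(1)} For every $\kappa>0$ there are $L$ and $m_0$ such that, for each $m\ge m_0$, the pairs with a common prefix of length $m$ and with $\rho(\omega,\omega')\ge2^{-\kappa m}$ form an $L$-separated set.

\textup{(2)} If \textup{(N)} holds, there is $L$ such that, for each $d_0>0$, the pairs with $\min_xd(\pi(\omega,x),\pi(\omega',x))\ge d_0$ form an $L$-separated set.
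\end{theorem}

The proof needs two lemmas. We use smooth charts $(t,y,z)$ centred at $\pi\xi$, defined near $[-1,1]\times\{(0,0)\}$ and depending continuously on $\xi\in\Sigma$ in the $C^\infty$ topology. They have \emph{order $j\ge1$} if the following conditions hold.
\begin{enumerate}
\item[(i)] The $t$-axis lies in $W^u(\pi\xi)$, and the plane $t=0$ lies in $W^s(\pi\xi)$. From the chart at $\xi$ to the chart at $\sigma\xi$, the map $f$ has the form
\begin{equation}\label{form}
\begin{aligned}
t&\mapsto t\,(\lambda^u_\xi+O(y,z)),\\
y&\mapsto\lambda^c_\xi y+P_\xi(t)z^j+O(y^2,yz,z^{j+1}),\\
z&\mapsto\lambda^{ss}_\xi z+O(y^2,yz,z^2).
\end{aligned}
\end{equation}
Here $|\lambda^{ss}_\xi|<|\lambda^c_\xi|<1<|\lambda^u_\xi|$, and $O(\cdots)$ is a combination of the listed monomials with smooth coefficients.
\item[(ii)] Let $\xi=(\omega,x)$, and let $x'$ be a future starting with $\xi_0$. Then $\pi(\omega,x')$ has coordinates $(t_\xi(x'),0,0)$ with $|t_\xi(x')|\le\frac12$, and its strong stable leaf satisfies
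\[y=T_\xi(x')z^j+O(z^{j+1}).\]
\end{enumerate}
The \emph{template} $T_\xi(x')$ is continuous in $(\xi,x')$. The function $t_\xi$ takes infinitely many values, so its powers are linearly independent.

\begin{lemma}\label{charts}
At least one of the following holds, and \textup{(a)} holds under \textup{(N)}.
\begin{enumerate}
\item[(a)] There are charts of some order $j$, an integer $k$ and a cylinder $U\subset\Sigma$ with the following properties. Every $P_\xi$ is a polynomial of degree less than $k$,
\begin{equation}\label{kchoice}
|\lambda^c_\xi|\,|\lambda^{ss}_\xi|^{-j}\,|\lambda^u_\xi|^{1-k}\le\tfrac12\quad\text{for all }\xi,
\end{equation}
and the functions $1,t_\xi,\dots,t_\xi^{k-1},T_\xi$ are linearly independent for $\xi\in U$.
\item[(b)] There are charts of every order.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $t$ be a linearizing parameter on the unstable leaves. The plane field $E^u\oplus E^c$ extends to a smooth invariant field along each unstable leaf \cite{hps}. Choose charts in which $\partial_t,\partial_y$ span this field along the axis, and $t=0$ is the stable leaf. The derivative normal to the axis is then triangular. If $A_\xi(t)$ is one of its diagonal entries, rescale the corresponding coordinate by
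\[\prod_{n\ge1}A_{\sigma^{-n}\xi}(t_{-n})/A_{\sigma^{-n}\xi}(0),\]
where $(t_{-n})$ is the backward orbit of $t$. The product converges in $C^\infty$, and the entry becomes independent of $t$. This gives charts of order $1$.

Suppose that we have charts of order $j$. The substitution $y\mapsto y-\phi_\xi(t)z^j$ preserves (i) and (ii), and replaces $P_\xi(t)$ by
\begin{equation}\label{cob}
P_\xi(t)+\lambda^c_\xi\phi_\xi(t)-(\lambda^{ss}_\xi)^j\phi_{\sigma\xi}(\lambda^u_\xi t).
\end{equation}
Choose $k$ satisfying \eqref{kchoice}. The operator $\phi\mapsto\lambda^c_\xi(\lambda^{ss}_\xi)^{-j}\phi(\cdot/\lambda^u_\xi)$ contracts all derivatives of order at least $k$. By a Neumann series, we can therefore choose $\phi_\xi$ so that \eqref{cob} is the Taylor polynomial of $P_\xi$ of degree $k-1$. We make this substitution.

Linear independence is an open condition on $\xi$. So if (a) fails for these charts, every $T_\xi$ is a polynomial in $t_\xi$ of degree less than $k$, with coefficients continuous in $\xi$. Take this polynomial as $\phi_\xi$. By invariance of the strong stable leaves, the polynomial \eqref{cob} vanishes at infinitely many points, hence identically. The substitution thus removes both $P_\xi$ and $T_\xi$, and gives charts of order $j+1$. By induction, (a) or (b) holds.

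Suppose that (a) fails at $j=1$. Then the smooth plane fields spanned by $\partial_t$ and $\phi_\xi(t)\partial_y+\partial_z$ along the axes form an invariant family. If $\pi\xi$ has a dense backward orbit, the field agrees with $E^u\oplus E^{ss}$ at all points of $\Lambda$ on the axis, as one sees by pulling back into the interior of a rectangle. By continuity and local product structure, the same holds near the origin for every $\xi$. So (N) fails.
\end{proof}

In recursions indexed by $l$, the symbol $\cE$ will stand for any function on $[-1,1]$ whose $C^k$ norm is exponentially small in $l$. The norm of a polynomial is the largest absolute value of its coefficients.

\begin{lemma}\label{poly}
Let $\lambda^u_l$ be the unstable multipliers along an orbit. Let $\tau_l$ map $[-1,1]$ into itself, with $\tau_l(0)=0$ and $\tau_l(t)=t/\lambda_l^u+\cE$. Suppose that
\[
u_{l+1}=(c_l+\cE)\,u_l\circ\tau_l+S_l+\cE ,
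\]
where the $c_l$ are constants with $|c_l|\asymp1$, and the $S_l$ are uniformly bounded polynomials of degree less than $k$. Put $g_l=|c_l||\lambda_l^u|^{1-k}$. Assume either that $g_l\le\frac12$ for all $l$, or that $g_l=1$ and $S_l=0$ for all $l$. Then the Taylor polynomial $J_l$ of $u_l$ at $0$ of degree $k-1$ satisfies
\[\|u_l-J_l\|_{C^k}=o(1+\|J_l\|),\]
uniformly for initial data bounded in $C^k$. In the second case we also have $1+\|J_l\|\ge\frac12(1+\|J_m\|)$ for $l\ge m$, once $m$ is large.
\end{lemma}
\begin{proof}
Let $A_l=\sup|u_l^{(k)}|$ and $B_l=\|J_l\|+1+2\sup_i\|S_i\|$. Since $\tau_l(0)=0$, the polynomial $J_{l+1}$ depends on $u_l$ only through $J_l$. In both cases, for some $\vartheta<1$,
\[
A_{l+1}\le g_l|\lambda^u_l|^{-1}A_l+C\vartheta^l(A_l+B_l),\qquad B_{l+1}\ge(g_l-C\vartheta^l)B_l .
\]
Hence $A_l/B_l\to0$, and the first assertion follows from Taylor's formula. The second follows from the inequality for $B_{l+1}$.
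\end{proof}

\begin{proof}[Proof of Theorem \ref{nonflat}]
Let $\omega,\omega'$ have a common prefix of length $m\ge0$, and let $x\in\Sigma_e^+$. We use charts of order $j$ at the sequences $\sigma^{l-m}(\omega,x)$, $l\ge0$, and index all their data by $l$. For $l$ at least some fixed large $l_0$, the unstable leaf of $\pi\sigma^{l-m}(\omega',x)$ is a graph $(y_l(t),z_l(t))$ over $[-1,1]$. Its $C^0$ norm decays exponentially, and each of its derivatives is bounded. By interpolation,
\[\|y_l\|_{C^k}+\|z_l\|_{C^k}\lesssim\vartheta_0^l,\]
where $\vartheta_0<1$ does not depend on $j$ or $k$. By \eqref{form}, there are maps $\tau_l$ as in Lemma \ref{poly} such that
\begin{equation}\label{rec}
\begin{aligned}
y_{l+1}&=\big[(\lambda^c_l+\cE)y_l+(P_l+\cE)z_l^j\big]\circ\tau_l,\\
z_{l+1}&=\big[\cE y_l+(\lambda^{ss}_l+\cE)z_l\big]\circ\tau_l .
\end{aligned}
\end{equation}

Let $l\ge\max\{m,l_0\}$. Let $\tilde x$ be a future that agrees with $x$ at times $0,\dots,l-m$, and put $x'=\sigma^{l-m}\tilde x$. At time $l-m$, the point coded by $(\omega,\tilde x)$ lies on the axis at $t_l(x')$. The point coded by $(\omega',\tilde x)$ lies on the graph, over some $\tilde t=t_l(x')+O(\vartheta_0^l)$. Their common stable leaf is a graph over the $(y,z)$-plane. So (ii) and \eqref{affine} give
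\begin{equation}\label{gap}
|F_{\tilde x}(\omega)-F_{\tilde x}(\omega')|\gtrsim G_l(x'):=\big|y_l(\tilde t)-T_l(x')z_l(\tilde t)^j+O(z_l(\tilde t)^{j+1})\big|,
\end{equation}
and the two sides are comparable when $l=m$.

\smallskip
{\bf Case I:} alternative (a) of Lemma \ref{charts} holds. We prove the conclusion of (2), taking $m=0$. This also gives (1). Indeed, if $\pi(\omega,x)=\pi(\omega',x)$ for one $x$, then the same holds for all $x$. By compactness, a positive lower bound on $\rho$ therefore gives some $d_0>0$.

Let $v$ be a long future word. By mixing, it extends to a future $x$ with $\sigma^n(\omega,x)\in U$, where $n=|v|+L_1$ and $L_1$ depends only on $U$. Let $\delta_0>0$ be small in terms of $d_0$. If $|F_x(\omega)-F_x(\omega')|\ge\delta_0$, uniform continuity gives the required bound on the whole cylinder of $v$. Otherwise
\[|y_{l_0}(0)|\lesssim|z_{l_0}(0)|+\delta_0\quad\text{and}\quad |y_{l_0}(0)|+|z_{l_0}(0)|\gtrsim d_0,\]
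so that $|z_{l_0}(0)|\gtrsim d_0$.

Regard \eqref{rec} as a linear recursion for $(y_l,z_l)$, with upper right entry $(P_l+\cE)z_l^{j-1}$. Let $\chi_l$ be the slope of the image of the line $z=0$ from time $l_0$. Then $\chi_{l_0}=0$ and
\[
\chi_{l+1}=\frac{\cE+(\lambda_l^{ss}+\cE)\chi_l}{\lambda^c_l+\cE+(P_l+\cE)z_l^{j-1}\chi_l}\circ\tau_l .
\]
Since $\sup|\lambda^{ss}/\lambda^c|<1$ and $l_0$ is large, induction gives $\chi_l=\cE$. Put $\hat z_l=z_l-\chi_ly_l$. Then
\[\hat z_{l+1}=(\lambda^{ss}_l+\cE)\,\hat z_l\circ\tau_l,\qquad z_l^j=\hat z_l^j+\cE y_l.\]
The maps $\tau_l$ contract towards $0$, so the first identity gives $\hat z_l/\hat z_l(0)=1+\cE$. Here the constants depend on $d_0$.

It follows that $u_l=y_l/\hat z_l(0)^j$ satisfies the first case of Lemma \ref{poly}, with $c_l=\lambda^c_l(\lambda^{ss}_l)^{-j}$ and $S_l(t)=(\lambda^{ss}_l)^{-j}P_l(t/\lambda^u_l)$. Hence
\[
G_n(x')=|\hat z_n(0)|^j\,\big|J_n(t_n(x'))-T_n(x')+o(1+\|J_n\|)\big| .
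\]
Consider the functions $(J\circ t_\xi-T_\xi)/(1+\|J\|)$ with $\xi\in U$ and $\deg J<k$. By (a), they lie in a compact set of non-zero continuous functions. So each of them has absolute value at least $c>0$ on some cylinder of length $L_2$, where $c$ and $L_2$ do not depend on $d_0$. Since $|\hat z_n(0)|\ge2^{-Cn}$, inequality \eqref{gap} gives the claim with $L=L_1+L_2$.

\smallskip
{\bf Case II:} alternative (b) holds. Only (1) remains to be proved. Choose $k$, and then $j$, such that for all $\xi$
\[
2\vartheta_0^j\le|\lambda^c_\xi||\lambda^u_\xi|^{1-k}\le2^{-2\kappa}.
\]
Let $\Gamma_l=\prod_{i<l}|\lambda^c_i||\lambda^u_i|^{1-k}$. Then $z_l^j/\Gamma_l=\cE$, so $u_l=y_l/\Gamma_l$ satisfies the second case of Lemma \ref{poly}. Hence
\[
G_l(x')=\Gamma_l\big|J_l(t_l(x'))+o(1+\|J_l\|)\big| .
\]
At $l=m$ this yields
\[2^{-\kappa m}\le\rho(\omega,\omega')\lesssim2^{-2\kappa m}(1+\|J_m\|).\]
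If $m$ is large, Lemma \ref{poly} now gives $\|J_l\|\ge1$ for all $l\ge m$, whatever the future $x$ is.

Given a long word $v$, take any $x$ extending it, and put $l=m+|v|-1$. The functions $J\circ t_\xi/\|J\|$, with $J\ne0$ of degree less than $k$, form a compact set of non-zero continuous functions. So $G_l\gtrsim\Gamma_l$ on a cylinder whose length is bounded independently of $m$. This proves (1).
\end{proof}

We next construct measures of large dimension. A \emph{block system} is a non-empty set $\cB$ of prefixes of pasts in $\Sigma_e^-$, all of the same length and all ending in $e$. Blocks can be concatenated freely. Let $\mu$ and $\mu^+$ be the uniform Bernoulli measures on the pasts $\omega=B_1B_2\cdots$ and on the futures made of blocks, and put $\mu_x=(F_x)_*\mu$. Let $\bar a<\bar b$ be the almost sure growth rates of $a$ and $b$ per block. Define
\[
h=\log\#\cB,\qquad q=\int H_\mu(B_1\,|\,F_x)\,d\mu^+(x),
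\]
\[
\gamma(\cB)=\frac{h-q}{\bar a},\qquad \Phi(\cB)=\frac{h-q}{\bar a}+\frac q{\bar b}=\gamma(\cB)+\frac{h-\gamma(\cB)\bar a}{\bar b}.
\]
Approximating conditional probabilities by continuous functions, we have
\begin{equation}\label{qinf}
q=\inf_\phi\iint-\log\phi(B_1\,|\,x,F_x(\omega))\,d\mu(\omega)\,d\mu^+(x).
\end{equation}
Here $\phi(\cdot\,|\,x,s)$ ranges over the positive probability vectors on $\cB$ that depend continuously on $(x,s)\in\Sigma_e^+\times\mathbb R$.

\begin{lemma}\label{lower}
Let $\cB$ be a block system and $\gamma=\gamma(\cB)$. As $t\to\infty$,
\[
\inf_{x\in\Sigma_e^+}H_t(\mu_x)\ge(\gamma-o(1))t,\qquad\int H_t(\mu_x)\,d\mu^+(x)\le(\gamma+o(1))t .
\]
Moreover, $\dim_HK_x\ge\Phi(\cB)$ for every $x\in\Sigma_e^+$.
\end{lemma}
\begin{proof}
Write $\omega=w_j\omega^j$ with $w_j=B_1\cdots B_j$. Let $X=F_x(\omega)$ and $n=\lceil t/\bar a\rceil$. With $I$ denoting mutual information, the chain rule gives
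\[H(X_t)\le\sum_{j<n}I(X;B_{j+1}\,|\,w_j)+H(X_t\,|\,w_n).\]
By \eqref{affine}, each term of the sum has $\mu^+$-average $h-q$. The last term is at most $\mathbb E(t-a(w_n))^++O(1)=o(t)$. This proves the upper bound.

Fix $\eps>0$, and choose $\phi$ for which the integral in \eqref{qinf} is less than $q+\eps$. By the theorems of Birkhoff and Egorov, there is a set $E$ with $\mu(E)>1-\eps$ on which $a(w_j)/j$, $b(w_j)/j$ and the averages of the terms
\[-\log\phi\big(B_{j+1}\,\big|\,x^{w_j},F_{x^{w_j}}(\omega^j)\big)\]
converge uniformly. This holds uniformly for all $x\in\Sigma_e^+$, because changing $x$ changes the $j$th term by $o(1)$.

Let $n_1=\lfloor(1-\eps)t/\bar a\rfloor$. Let $S\subset E$ satisfy $\operatorname{diam}F_x(S)\lesssim2^{-t}$, and suppose that its elements share their first $n_0\le n_1$ blocks. By \eqref{affine}:
\begin{enumerate}
\item[$(*)$] If two elements of $S$ have the same $w_j$, where $n_0\le j\le n_1$, then their values of $F_{x^{w_j}}(\omega^j)$ differ by $o(1)$ as $t\to\infty$.
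\end{enumerate}
At each node $w_j$ of the tree of prefixes of $S$, choose one such value $s$, and use $\phi(\cdot\,|\,x^{w_j},s)$ as transition probabilities. By $(*)$, every path of the tree from level $n_0$ to level $n_1$ has probability at least $2^{-(q+\eps)(n_1-n_0)-o(t)}$. This bounds the number of paths, and gives
\[
\mu(S)\le2^{-hn_1+(q+\eps)(n_1-n_0)+o(t)}.
\]

Taking $n_0=0$ proves the lower bound for the entropy. Now suppose that the image of $S\subset E$ in $K_x$ has diameter at most $2^{-t}$. By \eqref{sep} we may take $n_0=\lfloor(1-\eps)t/\bar b\rfloor$, and then $\mu(S)\le2^{-(\Phi(\cB)-O(\eps))t}$. The mass distribution principle finishes the proof.
\end{proof}

\begin{remark}\label{nearby}
Suppose that $\Lambda$ lies in a larger basic set $\tilde\Lambda$, which need not satisfy (D). Slide $K_x$ along unstable leaves to a sufficiently close local stable manifold of $\tilde\Lambda$. The image lies in $\tilde\Lambda$, and it also has Hausdorff dimension at least $\Phi(\cB)$.

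Indeed, the proof above used the geometry of the slice only through \eqref{sep} and $(*)$. The new backward orbits stay close to the old ones and are asymptotic to them. So \eqref{sep} persists, up to a harmless factor $2^{-o(|w|)}$. For $(*)$, suppose that two values of $F_{x^{w_j}}(\omega^j)$ differ by at least a fixed $\eta>0$, with $j$ large. A bounded number of iterates after time $-j$, the two old points are joined by an arc in a narrow cone around $E^c$, of length bounded below in terms of $\eta$. By continuity, so are the new points. By invariance of the cones, their distance at time $0$ is at least $2^{-a(w_j)-o(j)}$. This exceeds $2^{-t}$ for $j\le n_1$ and large $t$.
\end{remark}

\begin{theorem}\label{growth}
Let $\cB$ be a block system such that every future word of length $L+1$ starting with $e$ is the beginning of some block, read in the order of time. Suppose that each block $B$ has a set $V(B)\ni B$ of at most $Q$ blocks, and that the pairs $(B\omega,B'\omega')$ with $B'\in\cB\setminus V(B)$ form an $L$-separated set. Then
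\[\gamma(\cB)\ge\min\{1,(h-\log Q)/\bar a\}.\]
\end{theorem}
\begin{proof}
Assume that $\gamma=\gamma(\cB)<1$. Let $m$ be large, let $w$ be uniformly distributed in $\cB^m$, and let $\omega$ be independent of $w$ with law $\mu$. For a fixed future $x$, the variable $X=F_x(w\omega)$ has law $\mu_x$.

{\bf Step 1.} We show that there is $C>\bar a+1$ such that, for $i_1\ge Cm$,
\begin{equation}\label{fine}
\int H(X_{i_1}\,|\,\omega)\,d\mu^+(x)\ge(h-\log Q)m-o(m).
\end{equation}
Fix $\omega$, and fix two words $w=w_0B\cdots$ and $w'=w_0B'\cdots$ in $\cB^m$ with $B'\notin V(B)$. Reveal the blocks of $x$ one at a time, and apply $L$-separation to the known part of $x^{w_0}$. After boundedly many blocks, each new block supplies the required extension with conditional probability at least $1/\#\cB$.

Choose $C_1$ so large that the probability of failure in the first $C_1m$ blocks is $o((\#\cB)^{-2m})$. In case of success, \eqref{affine} gives $|F_x(w\omega)-F_x(w'\omega)|>2^{-Cm}$ for a suitable $C$. With probability $1-o(1)$ this holds for all such pairs at once. Then the words with a given value of $X_{i_1}$ form a tree with at most $Q$ branches at each node. There are at most $Q^m$ of them, and \eqref{fine} follows.

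{\bf Step 2.} We derive an inequality for convolutions. For each $i\geq 0$, the measure $\mu_x$ is an average of affine images of measures $\mu_{x^u}$, with ratios $\asymp2^{-i}$. Given a small $\eps>0$, concavity and Lemma \ref{lower} therefore provide $k$ such that
\[H_{i+k}(\mu_x)-H_i(\mu_x)\ge(\gamma-\eps)k\quad\text{for all $x$ and $i\geq 0$}.\]
Let $R$ be large. Call $x$ \emph{bad} if $H_R(\mu_x)>(\gamma+\eps)R$. The sum of the differences above over $1\le i\le R$ is $kH_R(\mu_x)+O(k^2)$. So if $x$ is not bad, only $O(\eps R/(1-\gamma))$ of them exceed $(1-\eps)k$.

Fix $\eta\in(0,1)$, and take $\eps$ small in terms of $\eta$. Let $\theta$ be a probability measure on an interval of bounded length. If $x$ is not bad and $H_R(\theta)\ge\eta R$, then the conclusion of Theorem \ref{inverse} fails for $\mu_x$ and $\theta$. So convolution with $\theta$ increases $H_R(\mu_x)$ by at least $\delta R$, where $\delta=\delta(\eta)>0$. Since $H_R(\theta)\le R+O(1)$, in all cases we have
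\begin{equation}\label{gain}
H_R(\mu_x*\theta)\ge(\gamma-o_R(1))R+\delta\big(H_R(\theta)-\eta R-R\,\mathbf 1_{\rm bad}(x)\big).
\end{equation}

{\bf Step 3.} We apply \eqref{gain} at each scale. Let $l$ be large in terms of $R$, and let $m$ be much larger. The \emph{type} $\zeta$ of $w$ consists of its last $l$ blocks, the sign of $r_{w,x}$, and the integer part of $2^R\log|r_{w,x}|$. Thus $H(\zeta)=O(\log m)$. Choose a word $w_\zeta$ of each type.

Let $i\ge i_0=\lceil(\bar a+\eta)m\rceil$. Write $\omega=u\omega'$, where $u$ is the shortest initial string of blocks for which $r=r_{w_\zeta u,x}$ satisfies $|r|\le2^{-i}$. Put $x'=x^{w_\zeta u}$ and $Y=c_{wu,x}$. By \eqref{affine} and the choice of $l$,
\begin{equation}\label{conv}
X=Y+rF_{x'}(\omega')+O(2^{-i-R}).
\end{equation}
Given $(\zeta,u)$, the quantities $r$ and $x'$ are constant, and $\omega'$ has law $\mu$ and is independent of $Y$. With probability tending to $1$ as $m\to\infty$, uniformly in $i$, the word $u$ has at least $l$ blocks. In that case $|r|\asymp2^{-i}$.

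We claim that $x'$ is bad with probability $o_R(1)$ when $m$ is large. For $u''\in\cB^l$, the probability that $u$ ends in $u''$ is at most $\mu[u'']\sum\mu[u']$. The sum runs over the words $u'$ with $a(u')$ in a certain interval of bounded length, so it is bounded independently of $l$. Also, the first $l$ blocks of $x'$ determine $H_R(\mu_{x'})$ up to $O(1)$. Finally, the set of futures whose entropy $H_R$ exceeds $(\gamma+\eps/2)R$ has $\mu^+$-measure $o_R(1)$, by Lemma \ref{lower} and Markov's inequality. This proves the claim.

By \eqref{conv}, $H(X_i\,|\,Y_i)=O(1)$. Condition on $(\zeta,u,Y_i)$, rescale by $1/r$, and apply \eqref{gain}. We get
\begin{align*}
H(X_{i+R}\,|\,X_i)&\ge H(X_{i+R}\,|\,\zeta,u,Y_i)-O(1)\\
&\ge(\gamma-o_R(1))R+\delta\big(H(Y_{i+R}\,|\,Y_i,\zeta,u)-\eta R\big).
\end{align*}
Given $(\zeta,\omega)$, the variable $X$ is a translate of $Y$ up to $O(2^{-i-R})$. So the last entropy equals $H(X_{i+R}\,|\,X_i,\zeta,\omega)+O(1)$. Summing in steps of $R$ from $i_0$ to some $i_1\in[Cm,Cm+R]$, we obtain
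\begin{align*}
H(X_{i_1})-H(X_{i_0})\ge{}&(\gamma-o_R(1))(i_1-i_0)\\
&+\delta\big(H(X_{i_1}\,|\,\omega)-H(X_{i_0})-H(\zeta)-\eta i_1\big).
\end{align*}
Integrate in $x$, and use Lemma \ref{lower} and \eqref{fine}. Divide by $m$, let $m\to\infty$, and then let $R\to\infty$. The result is
\[h-\log Q-\gamma(\bar a+\eta)\le C\eta.\]
Since $C$ does not depend on $\eta$, the theorem follows.
\end{proof}

\begin{corollary}\label{words}
Let $\eta>0$ be small, and let $n$ be large in terms of $\eta$. Let $W$ be a set of at least $2^{h_0}$ prefixes of length $n$ of pasts in $\Sigma_e^-$, with $a(w)=a+O(1)$ and $b(w)=b+O(1)$. Suppose that each of their cylinders is within $\rho$-distance $2^{-a}$ of at most $Q$ of them. Put $\gamma_0=\min\{1,(h_0-\log Q)/a\}$. Then some block system satisfies
\[
\gamma(\cB)\ge\gamma_0-O(\eta),\qquad\Phi(\cB)\ge\gamma_0+\frac{h_0-\gamma_0a}{b}-O(\eta).
\]
Under \textup{(N)} this holds with $Q=1$, without the assumption on distances.
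\end{corollary}
\begin{proof}
At the cost of a factor $2^{-O(\eta n)}$ in $\#W$, we may assume that the words have a common prefix of length $m=\lfloor\eta n\rfloor$ and a common last symbol. We have $2^{-a}\ge2^{-\kappa m}$ with $\kappa=O(1/\eta)$. Take $L$ from Theorem \ref{nonflat}; it does not depend on $n$.

Let $\cB$ consist of all words $wu$, where $w\in W$ and $u$ is any word of length $L+L_0$ ending in $e$. By mixing, $\cB$ meets the first requirement of Theorem \ref{growth} if the constant $L_0$ is large. By Theorem \ref{nonflat}(1), it meets the second with $O_L(Q)$ in place of $Q$. Under (N) we may take $V(B)=\{B\}$, by \eqref{sep} and Theorem \ref{nonflat}(2). Since $\bar a=a+O_L(1)$ and $\bar b=b+O_L(1)$, both estimates follow from Theorem \ref{growth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
In Steps 1--4 we assume (D). Let
\[D_H=\sup\Phi(\cB),\qquad\gamma^*=\sup\gamma(\cB),\]
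where the suprema are over all symbols $e$ and all block systems.

{\bf Step 1.} We prove that $\dim_HK_x=D_H$ for every $x$, and that $\dim_H\Lambda=t_u+D_H$. The lower bounds follow from Lemma \ref{lower} and \eqref{slicing}. For the upper bounds, let $s>0$ be smaller than $\dim_HK_x$ for some $x$, or smaller than $\dim_H\Lambda-t_u$. We must show that $s\le D_H$.

Take a Frostman measure of exponent $s$ on $K_x$, or of exponent $t_u+s$ on a rectangle. Lift it to $\Sigma$ and project it to the pasts. This gives a probability measure $\nu$ on some $\Sigma_e^-$. By \eqref{dist}, together with (U) in the second case,
\begin{equation}\label{frost1}
\nu(A)\lesssim2^{-sb(w)}\quad\text{if $A\subset[w]$ has $\rho$-diameter $O(2^{-b(w)})$}.
\end{equation}
In each stable slice, the image of $[w]$ is covered by $O(2^{b(w)-a(w)})$ sets of diameter $2^{-b(w)}$. So, in the same way,
\begin{equation}\label{frost2}
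\nu[w]\lesssim2^{b(w)-a(w)-sb(w)}.
\end{equation}

The $\rho$-diameter of $[w]$ is at most $C_12^{-a(w)}$. Put $C_0=2C_1+2$, and let $B(\omega,\delta)$ denote closed $\rho$-balls. If $w$ is the prefix of length $n$ of $\omega$, let $a_n,b_n$ be the integer parts of $a(w),b(w)$, and put
\[
h_n=\lfloor-\log\nu[w]\rfloor,\qquad h'_n=\lfloor-\log\nu B(\omega,C_02^{-a_n})\rfloor .
\]
For almost every $\omega$ we have $0\le h_n'\le h_n\le Cn$ for all large $n$. So we need only consider $O(n^4)$ values $(a,b,h,h')$ of the quadruple $(a_n,b_n,h_n,h_n')$.

Fix one such value, and put $\delta=2^{-b}$. Let $S$ be the set of $\omega$ with this quadruple for which $\nu B(\omega,\delta)\ge n^6\delta^s2^{h-h'}$. A maximal disjoint family of balls $B(\omega_i,\delta)$ with $\omega_i\in S$ has at most $n^{-6}\delta^{-s}2^{h'-h}$ members, and the doubled balls cover $S$. The $n$-cylinders meeting $S\cap B(\omega_i,2\delta)$ have measure $\asymp2^{-h}$ and lie in $B(\omega_i,C_02^{-a})$. So there are $O(2^{h-h'})$ of them, and \eqref{frost1} gives $\nu(S)\lesssim n^{-6}$. By the Borel--Cantelli lemma, almost every $\omega$ satisfies
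\begin{equation}\label{twoscale}
-\log\nu B(\omega,2^{-b_n})\ge sb_n-(h_n-h'_n)-o(n).
\end{equation}

For such an $\omega$, start from a large $n_0$, and let $n_{i+1}$ be the least $n>n_i$ with $C_02^{-a_n}\le2^{-b_{n_i}}$. Then $a_{n_{i+1}}=b_{n_i}+O(1)$, and \eqref{twoscale} gives
\[
\frac{h'_{n_{i+1}}}{a_{n_{i+1}}}+\frac{h_{n_i}-h'_{n_i}}{b_{n_i}}\ge s-o(1).
\]
The ratios $h_n'/a_n$ are bounded. Averaging over $i$, we find that for every $\eta>0$ there are infinitely many $n$ with
\begin{equation}\label{goodscale}
\frac{h'_n}{a_n}+\frac{h_n-h'_n}{b_n}\ge s-\eta .
\end{equation}

By the Borel--Cantelli lemma again, for infinitely many $n$ inequality \eqref{goodscale} holds on a set of measure at least $n^{-2}$. A subset of measure $\gtrsim n^{-6}$ has a constant quadruple $(a,b,h,h')$. Let $W$ be the set of its prefixes of length $n$. Then $\#W\gtrsim n^{-6}2^h$. By the choice of $C_0$, Corollary \ref{words} applies with $Q=O(2^{h-h'})$. It gives
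\[
D_H\ge\min\Big\{1+\frac{h-a}b,\ \frac{h'}a+\frac{h-h'}b\Big\}-O(\eta).
\]
By \eqref{frost2} and \eqref{goodscale}, the right side is at least $s-O(\eta)$. Hence $D_H\ge s$.

{\bf Step 2.} We treat the box dimension. Let $A_x\subset\mathbb R$ be the range of $F_x$. We claim that, uniformly in $x$,
\begin{equation}\label{projbox}
\cN(A_x,2^{-t})=2^{(\gamma^*+o(1))t}.
\end{equation}
The lower bound follows from Lemma \ref{lower} and \eqref{affine}. For the upper bound, suppose that for arbitrarily large $t$ some $A_x$ contains $2^{\gamma't}$ points that are $2^{-t}$-separated. Then $\gamma'\le1$. Choose a past for each point, and take its shortest prefix with $a(w)\ge t$. Each prefix arises $O(1)$ times. Fixing the length and the integer part of $b(w)$ leaves $\gtrsim t^{-2}2^{\gamma't}$ words. Corollary \ref{words} applies to them with $Q=O(1)$, and gives $\gamma^*\ge\gamma'$. This proves \eqref{projbox}.

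Now divide $K_x$ into pieces according to the shortest prefixes with $b(w)\ge t$. By \eqref{affine}, \eqref{dist} and \eqref{projbox}, the covering number of each piece at scale $2^{-t}$ is $2^{\gamma^*(b(w)-a(w))+o(t)}$. By \eqref{sep}, a set of diameter $2^{-t}$ meets $O(t)$ pieces. Define $D_B$ by
\begin{equation}\label{DB}
P_\Lambda\big(f,\ \gamma^*\log\|Df|_{E^c}\|+(D_B-\gamma^*)\log\|Df|_{E^{ss}}\|\big)=0 .
\end{equation}
By the Gibbs property, the sum of $2^{-\gamma^*a(w)-(D_B-\gamma^*)b(w)}$ over the pieces is $\asymp1$. Hence $\cN(K_x,2^{-t})=2^{(D_B+o(1))t}$, uniformly in $x$. So every stable slice has box dimension $D_B$, and \eqref{boxsum} gives $\dim_B\Lambda=t_u+D_B$. This proves (1) under (D).

{\bf Step 3.} We prove (2) under (D). Code $\Lambda_g$ by the same subshift, and fix a block system. The numbers $t_u$, $\bar a$ and $\bar b$ are continuous in $g$. The number $q$ depends only on the partition into strong stable leaves. So in \eqref{qinf} we may replace $F_x$ by any other transversal coordinate. The stable and strong stable leaves vary continuously with $g$ in the $C^1$ topology, and we can choose this coordinate continuously in $g$.

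Then $q$ is an infimum of continuous functions of $g$, so $\gamma(\cB)$ and $\Phi(\cB)$ are lower semicontinuous. The same follows for their suprema $\gamma^*$ and $D_H$. It also follows for $D_B$, since the solution of \eqref{DB} is increasing in $\gamma^*$ and continuous in $(\gamma^*,g)$.

{\bf Step 4.} Assume (N), and let $0<s<t_s$. Along a word $w$ we have
\[\varphi^s(Df^{|w|}|_{E^s})\asymp2^{-\max\{sa(w),\,a(w)+(s-1)b(w)\}}.\]
The pressure at $s$ is positive. So for large $n$ there are a symbol $e$ and a set $W$ of prefixes of length $n$, with $a(w)=a+O(1)$ and $b(w)=b+O(1)$, such that
\[h_0=\log\#W\ge\max\{sa,\,a+(s-1)b\}.\]
Corollary \ref{words} with $Q=1$ gives
\[D_H\ge\min\{h_0/a,\ 1+(h_0-a)/b\}-O(\eta)\ge s-O(\eta).\]
Thus $D_H\ge t_s$. Lemma \ref{upper} and Step 3 now give (3) under (N).

{\bf Step 5.} Assume (R), and let $0<s<t_s$. We show that all stable slices have Hausdorff dimension greater than $s$, both for $f$ and for all $C^\infty$ diffeomorphisms that are $C^1$-close to $f$. By \eqref{slicing} and Lemma \ref{upper}, this proves all the remaining assertions.

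Take $\Lambda'$ from Theorem \ref{katok}, with $\eps$ small. By mixing, every local stable manifold of $\Lambda$ has a backward iterate containing a disc as close as we like to a given local stable manifold of $\Lambda'$.

Suppose first that $\chi_1=\chi_2$. Transfer the measure of maximal entropy on the pasts of $\Lambda'$ to such a disc, along unstable leaves. For large $n$, distinct $n$-cylinders are at distance at least $2^{-(\chi_2+2\eps)n}$. So the slice has dimension at least $(h-\eps)/(\chi_2+2\eps)>s$. This estimate persists under $C^1$ perturbations.

Suppose now that $\chi_1<\chi_2$. Then $t_s(\Lambda')>s$. By Steps 3 and 4 and Remark \ref{nearby}, it suffices to find a horseshoe satisfying (N) that contains $\Lambda'$ and lies in $\Lambda$. Assume that there is none.

Fix a periodic point $p\in\Lambda'$, of period $n_p$. The line field $E^c$ extends invariantly to $W^u(p)\cap\Lambda$, and $E^{ss}$ to $W^s(p)\cap\Lambda$, continuously along these leaves. Let $z\in\Lambda$ be a homoclinic point of $p$ with $E^c(z)\ne E^{ss}(z)$. The union of $\Lambda'$ and the orbit of $z$ then has a dominated splitting. So it lies in a horseshoe $\Lambda_z\subset\Lambda$ satisfying (D).

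Since (N) fails for $\Lambda'$ and $\Lambda_z$, their bundles $E^u\oplus E^{ss}$ extend to smooth plane fields $\Pi$ and $\Pi_z$ near $p$ in $W^u(p)$. The fields $\Pi$, $Df^{n_p}\Pi$ and $\Pi_z$ agree at the points of $\Lambda'$, which accumulate at $p$. Hence they agree to infinite order at $p$. It follows that successive fields $Df^{in_p}\Pi$ are superexponentially close on compact arcs of $W^u(p)$, and converge to a continuous field $\Pi_\infty$. For the same reason, $Df^{in_p}\Pi_z$ has the same limit. So every homoclinic point $z\in\Lambda$ of $p$ satisfies
\begin{equation}\label{twolines}
E^{ss}(z)=E^c(z)\quad\text{or}\quad E^u(z)\oplus E^{ss}(z)=\Pi_\infty(z).
\end{equation}

Let $o$ be the periodic point given by (R), let $n_o$ be its period, and put $A=D_of^{n_o}|_{E^s}$. Choose $z^-\in W^u(p)\cap W^s(o)$ and $z^+\in W^u(o)\cap W^s(p)$ in $\Lambda$. By shadowing, there are homoclinic points $z_k\in\Lambda$ of $p$ such that $z_k\to z^-$ along $W^u(p)$ and $f^{kn_o}z_k\to z^+$ along $W^s(p)$. Moreover, for some $\vartheta<1$,
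\[d(f^iz_k,f^io)\lesssim\vartheta^{\min\{i,\,kn_o-i\}}\qquad(0\le i\le kn_o).\]
The map $A$ is conjugate to a multiple of a rotation, and $E^s$ is H\"older, so the errors in the derivative along these orbits are summable. Hence there are fixed isomorphisms $H^\pm$ such that, as projective maps,
\[D_{z_k}f^{kn_o}|_{E^s}=H^+A^kH^-+o(1).\]
Therefore $E^{ss}(z_k)=(H^+A^kH^-)^{-1}E^{ss}(z^+)+o(1)$. By (R), the projective order of $A$ is at least three, so this sequence has at least three accumulation lines. By \eqref{twolines} it has at most two. This contradiction finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
{\bf Step 1.} We construct the horseshoe. Choose $k>2$ with $\log(1+2/k)<1/(2r+3)$. The alphabet is $\{0,1\}\cup\cC$, where $\#\cC=k$; we call $0$ and $1$ \emph{bits}. For each symbol $i$, choose a closed interval $I_i\subset(0,1)$. We take these intervals disjoint and of a common length $\ell\le\frac14$. Let $T$ map each $I_i$ affinely and increasingly onto $[0,1]$. We identify futures with points of the Cantor set of $T$, and write $I_v$ for the interval of a word $v$.

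Let $\psi:[0,1]\to[0,1]$ be smooth, equal to $1$ on $\bigcup I_i$ and to $0$ near the endpoints. For $n\ge1$, consider the words $v$ made of $n$ bits, the first of which is $1$, followed by $n$ symbols of $\cC$. All the corresponding intervals $I_v$ are disjoint. Put
\[\phi=\ell^{2n(r+1)}\,\psi\circ T^{2n}\quad\text{on }I_v,\]
and $\phi=0$ elsewhere. The part of $\phi$ belonging to a given $n$ has $C^r$ norm $O(\ell^{2n})$, so $\phi$ is $C^r$.

Fix distinct numbers $z_i\in(-1,1)$ and a small $\delta>0$. Put $\lambda_0=\lambda_1=\frac14$, and $\lambda_i=\delta$ for $i\in\cC$. Define
\[
f(t,y,z)=(Tt,\ \lambda_iy+\phi(t),\ \delta^2z+z_i)\quad\text{on }I_i\times[-1,1]^2 .
\]
This is an orientation-preserving embedding of disjoint boxes. So it extends to a $C^r$ diffeomorphism supported in a ball, which we place in $M$. The maximal invariant set $\Lambda$ in the boxes is a horseshoe satisfying (D). The point with past $\omega=\omega_1\omega_2\cdots$ and future $x$ has coordinates
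\begin{equation}\label{series}
t=x,\quad y=\sum_{n\ge1}\lambda_{\omega_1}\cdots\lambda_{\omega_{n-1}}\,\phi(\omega_n\cdots\omega_1x),\quad z=\sum_{n\ge1}\delta^{2n-2}z_{\omega_n}.
\end{equation}
These are uniformly Lipschitz in $x$. So all unstable slices have Hausdorff and box dimension $t_u=\log(k+2)/\log(1/\ell)$.

{\bf Step 2.} We give lower bounds. Put $\varrho=\ell^{2(r+1)}/4$ and $d=1/\log(1/\varrho)$. Let $m(x)\in[0,\infty]$ be the length of the first run of $\cC$-symbols in $x$, with $m(x)=0$ if there is none.

Suppose that $m(x)=\infty$ and that $\omega$ consists of bits. Then $y$ is a positive multiple of $\sum\omega_n\varrho^n$, with a factor depending only on the number of bits in $x$. These sums form a self-similar set of dimension $d$, so $\dim_HK_x\ge d$. Letting $x$ range over $\cC^{\mathbb N}$ and projecting to the $(t,y)$-plane, we also get
\begin{equation}\label{exlow}
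\dim_H\Lambda\ge\frac{\log k}{\log(1/\ell)}+d>t_u .
\end{equation}
The last inequality holds by the choice of $k$, because $\log(1/\varrho)\le(2r+3)\log(1/\ell)$.

{\bf Step 3.} We give upper bounds. Let $N$ be large, and put $n_*=\lceil dN\log(1/\delta)\rceil$, so that $\varrho^{n_*}\le\delta^N$. Fix $x$. Up to $O(\delta^N)$, the coordinate $z$ is determined by the first $N$ symbols of $\omega$. To the same precision, we may cut off the series for $y$ at $n=\lceil N\log(1/\delta)\rceil$, or at the $N$th $\cC$-symbol of $\omega$ if that comes first. There are at most $(C\log(1/\delta))^N$ choices for the positions of the $\cC$-symbols in this range, with $C$ an absolute constant.

Fix these positions. The $n$th term of the series is then determined by $\omega_n$. It can be non-zero only if $\omega_n$ is a bit whose distance to the next $\cC$-run, in the order of time, is at most the length of that run. So each run activates at most as many positions as its length. Of the runs meeting $x$, only the first can activate a position in the past. The $i$th past position that it activates contributes at most $4\varrho^i$, so only the first $n_*$ of them matter.

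Altogether at most $N+\min\{m(x),n_*\}$ bits matter. Hence
\begin{equation}\label{excover}
\cN(K_x,\delta^N)\lesssim\delta^{-\eps N}\,2^{\min\{m(x),n_*\}},
\end{equation}
where $\eps=\eps(\delta)\to0$ as $\delta\to0$. In particular, $\overline{\dim}_BK_x\le\eps$ if $m(x)<\infty$.

To cover $\Lambda$, choose $n$ with $\ell^n\asymp\delta^N$, and sum \eqref{excover} over the $(k+2)^n$ futures $v000\cdots$ with $|v|=n$. The proportion of these futures with $m(x)\ge i$ is at most $(k/(k+2))^{i-1}$. So the mean of $2^{\min\{m(x),n_*\}}$ is $O((2k/(k+2))^{n_*})$, and
\begin{equation}\label{exup}
\overline{\dim}_B\Lambda\le t_u+\eps+d\log\frac{2k}{k+2}.
\end{equation}

{\bf Step 4.} The numbers $k$, $\ell$, $d$ and $t_u$ do not depend on $\delta$. So for small $\delta$, \eqref{exlow} and \eqref{exup} give
\[
t_u+\eps<\dim_H\Lambda\le\overline{\dim}_B\Lambda<t_u+d .
\]
Let $p\in\Lambda$ have code $(\omega,x)$. If $m(x^w)=\infty$ for every prefix $w$ of $\omega$, then every stable slice at $p$ has Hausdorff dimension at least $d$. Otherwise all sufficiently small stable slices at $p$ have upper box dimension at most $\eps$. Both cases occur, and \eqref{sum} fails in each of them.
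\end{proof}

\end{document}
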